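# Quantum Obfuscation from Classical Obfuscation and One-Way Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct indistinguishability obfuscation (iO) for quantum circuits in the plain model. We assume only sub-exponentially secure post-quantum iO for classical circuits and sub-exponentially secure post-quantum one-way functions. The obfuscator is reusable for all pseudo-deterministic circuits and for all circuits that implement a unitary. It is single-use for arbitrary circuits. Earlier obfuscators for these classes were proven secure only relative to an oracle, or under uninstantiated assumptions about quantum circuits.

The proof has two parts. We first encode a circuit so that a few local rewriting moves cannot be detected. We then show that any two circuits that block-encode the same matrix are joined by an exponentially long sequence of these moves, in which every circuit has polynomial size.

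## 1 Introduction

An obfuscator rewrites a program so that it computes the same thing but conceals how. Virtual black-box (VBB) security is unattainable in general [BGI+12], even if the output is a quantum state [ABDS21]. Indistinguishability obfuscation asks only that equivalent programs have indistinguishable obfuscations, and it suffices for much of cryptography [SW14].

Bartusek, Kitagawa, Nishimaki and Yamakawa [BKNY23] gave the first obfuscator for an expressive class of quantum circuits. They obfuscate pseudo-deterministic circuits relative to a classical oracle, assuming learning with errors (LWE). Later work removed LWE and allowed quantum auxiliary input [BBV24], reached unitaries [HT25] and channels [HT26], and made the obfuscated program classical [BGMS25, Man26]. All of these proofs need an oracle, and replacing the oracle by classical iO is a heuristic.

Without an oracle much less is known. Broadbent and Kazmi [BK21] obtain single-use iO for circuits with logarithmically many non-Clifford gates. The null-circuit obfuscator of [BM22] needs a verification protocol that is obtained in the random oracle model. The unitary obfuscator of [GGHL26] rests on new assumptions about quantum circuits. Thus the following question from [BKNY23] has stayed open (see also [BMM26]).

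> *Does obfuscation of classical circuits imply obfuscation of quantum circuits?*

**Results.** We show that it does, for sub-exponential security and given one-way functions.

**Theorem 1.1.** *Assume sub-exponentially secure post-quantum classical iO and one-way functions. Then there is reusable iO, in the plain model, for all polynomial-size pseudo-deterministic quantum circuits and for all polynomial-size circuits that implement a unitary.*

**Theorem 1.2.** *Under the same assumptions there is single-use iO, in the plain model, for all polynomial-size quantum circuits, including sampling circuits and general channels.*

Theorem 1.1 removes both the oracle and LWE from the main result of [BKNY23], and extends it to quantum inputs and outputs. Theorem 1.2 removes the restriction on non-Clifford gates from [BK21]. Independent copies give any bounded number of uses.

**On the guarantee.** We prove iO rather than VBB security, as one must in the plain model. As in [BKNY23], the obfuscated program is quantum. It consists of one obfuscated classical circuit and a stabilizer state with a pseudorandom phase. Two pseudo-deterministic circuits count as equivalent if they compute the same function. Other circuits count as equivalent if their channels are equal or exponentially close; we do not handle every negligible distance. The separation of [BMM26] concerns classical ciphertexts and falsifiable assumptions, so it does not apply.

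**Building blocks.** We introduce *encoded schedules* (Section 4) and use them to obfuscate *block-encodings* (Section 5). Several ingredients come from earlier work.

- Operating on encoded qubits through classical programs that decode Pauli measurements goes back to [BKNY23, BBV24]. In [Man26] such programs also carry the non-Clifford gates.
- Claim 4.4 adapts the subspace-hiding argument of [Zha19].
- Our use of masks is punctured programming [SW14, CLTV15].
- Proving iO security through local equivalences follows [JJ22].
- Lemma 5.7 uses the path-sum view of circuits [DHH+05].

**Open problems.** Can Theorem 1.2 be made reusable? Can the obfuscated program be classical under these assumptions? Can one handle quantum auxiliary input, or circuits at an arbitrary negligible distance?

## 2 Technical Overview

**Encoded schedules.** We write a computation as a list of steps. Each step reads some logical qubits in the $X$ or $Z$ basis and applies a sign that depends on the values. Step $t$ has a public physical measurement basis, called its *frame*. Each of its reads is represented by a secret Pauli operator that is diagonal in the frame. Further secret operators in the frame serve as checks. A classical program tests the checks and outputs the sign. Between steps, the state carries a pseudorandom phase mask.

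**Moving a gate.** Suppose that a gate commutes with steps $t$ and $t+1$. If it were a function of the physical qubits on which the mask between them depends, we could absorb it into the mask, and so move it from one step to the other.

To arrange this, we give each logical observable a second representative, its *shadow*, on those qubits. A shadow has a random sign that nothing uses, so adding it does not change the state. We then let the program check that the two representatives agree. This check is distributed exactly like the existing ones, and adding one check to many is undetectable under iO. A similar argument moves a controlled Pauli through a step with which it does not commute.

**From local moves to equivalence.** The evaluator can touch logical data only at two *ports*, which open when the work qubits are in the state $|+\rangle$. Gates that act only when a port is closed can be pushed off the end of the schedule. It follows that the basis states of a work register can be permuted for free.

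Let $V_0$ and $V_1$ have the same block $B$. We run a weighted combination of them and transfer weight from $V_0$ to $V_1$ in exponentially small portions. A small enough portion can be expanded into its Feynman paths without exceeding the available normalization. The paths of the difference cancel, so transferring the portion amounts to permuting paths. This is done one transposition at a time, with a counter keeping each hybrid small.

**Channels.** Two dilations of a channel differ by an isometry on the discarded qubits, which may be inefficient. We add a tiny depolarizing term and use it to factor this isometry into exponentially many efficient pieces. Each piece acts on qubits that the evaluator never sees.

## 3 Preliminaries

Adversaries are non-uniform quantum circuits of size $\mathrm{poly}(\lambda)$ with quantum advice. Bounds hold for all large $\lambda$. Arithmetic on bits is over $\mathbb F_2$.

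### 3.1 Quantum information

Circuits use the gates $\mathcal G=\{e^{-i\pi/4}H,S,\mathrm{CNOT},\mathrm{Toffoli}\}$, may add ancillas, and may discard qubits. We take ancillas to start in $|+\rangle$. On four or more qubits, $\mathcal G$ generates a dense subgroup of the special unitary group. So, by Solovay–Kitaev [KSV02], any constant-size gate can be approximated to error $2^{-\kappa}$, global phase included, with $\mathrm{poly}(\kappa)$ gates and $O(1)$ reusable ancillas. The choice of gate set is therefore immaterial.

**Phase gates.** A *read* is an observable $X_j$ or $Z_j$. Its *value*, written $x_j$ or $z_j$, is the bit $v$ for which the eigenvalue is $(-1)^v$. A *phase gate* is given by a set of reads on distinct qubits and a Boolean circuit $f$ of their values. It applies $(-1)^f$. The gates $X$, $Z$, CZ, CNOT and Toffoli are phase gates. Moreover
$$\mathrm{CZ}\cdot(-1)^{x_1x_2}\cdot\mathrm{CZ}=\mathrm{SWAP}\cdot(H\otimes H),$$
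since both sides are the reflection that negates $\frac12(1,-1,-1,-1)$.

The *real form* of $U=U_1+iU_2$ is $U_1\otimes I+U_2\otimes XZ$, on one extra qubit [BV97]. It acts as $U$ when the extra qubit is $|{-i}\rangle=(|0\rangle-i|1\rangle)/\sqrt2$, and as $\overline U$ on the orthogonal state. Taking real forms preserves products and norms. The real form of $S$ is controlled-$XZ$, and that of $e^{-i\pi/4}H$ is $H\otimes ZH$. Hence the real form of any $\mathcal G$-circuit is a circuit of phase gates.

**Blocks.** Let $V$ act on an *interface* $\mathcal I$ and a *work register* $\mathcal W$. Its *block* is $B(V)=\langle+|_{\mathcal W}V|+\rangle_{\mathcal W}$. For circuits of phase gates we use four constructions.

- Composing circuits with disjoint work qubits multiplies their blocks.
- Running one of eight circuits, selected by three fresh work qubits, averages their blocks.
- A gate $(-1)^{f(r)}$ on fresh work qubits $r$ has as its block the scalar $\mathbb E_r(-1)^{f(r)}$, the *mean* of $f$. We write $\gamma V$ for $V$ preceded by such a gate of mean $\gamma$.
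- For a predicate $p$ of some reads and a fresh work qubit $j$, the gate $(-1)^{z_j(1+p)}$ has as its block the projector onto $p=1$.

**Imported Theorem 3.1** ([BCC+14, GSLW19]).

1. *Let $d$ be an odd constant, $V$ a unitary, and $M$ an isometry from the range of a projector $\Pi$ into that of a projector $\Pi'$. Suppose $\|\Pi'V\Pi-\sin(\frac{\pi}{2d})M\|\le\delta$. Then $d$ alternating applications of $V$ and $V^\dagger$, separated by reflections about $\Pi'$ and $\Pi$, act on the range of $\Pi$ as $M$, up to error $O(\delta)$.*
2. *Let a Hermitian matrix $H$ be the block of a circuit with $a$ ancillas. Let $P$ be a real even polynomial of degree $d$ that is bounded by 1 on $[-1,1]$. Then $P(H)$ is the block of a circuit with $O(a)$ ancillas, $d$ calls to the given circuit or its inverse, and $O(ad)$ other one- and two-qubit gates.*

**Imported Theorem 3.2** ([AC02], [CLLZ21, Lemma B.12]). *If an algorithm given a state depending on $s$ predicts $r\cdot s$ for uniform $r$ with probability $\frac12+\alpha$, then $s$ can be extracted from that state with probability $4\alpha^2$ and polynomial overhead.*

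### 3.2 Obfuscation

**Definition 3.3.** An *indistinguishability obfuscator* for a class of quantum circuits consists of polynomial-time quantum algorithms $\mathsf{Obf}$ and $\mathsf{Eval}$ with the following properties.

- **Correctness.** The obfuscator is *reusable* if $q$ successive runs of $\mathsf{Eval}$ on one copy of $\mathsf{Obf}(1^\lambda,Q)$ are within $q\cdot\mathrm{negl}(\lambda)$ of $q$ applications of the functionality of $Q$, even on entangled inputs. It is *single-use* if this holds for $q=1$.
- **Security.** If $Q_0$ and $Q_1$ are equivalent and padded to the same size and width, then their obfuscations are computationally indistinguishable.

A circuit is *pseudo-deterministic* if it computes some function with probability at least $2/3$ on every classical input. Two such circuits are equivalent if the functions agree. A circuit *implements a unitary* if it is negligibly close to a unitary channel in diamond norm. For these circuits and for general circuits, equivalence means diamond distance at most $2^{-\kappa}$. Here $\kappa$ is a fixed polynomial in $\lambda$ and the input length for Theorem 1.1, and in $\lambda$ and the width for Theorem 1.2.

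**Assumption.** There are a perfectly correct classical obfuscator $i\mathcal O$, a one-way function $g$, and a constant $c>0$ such that, at security parameter $k$, quantum attacks of size $2^{k^c}$ on either have advantage at most $2^{-k^c}$.

Sub-exponentially secure puncturable pseudorandom functions (PRFs) follow from $g$ in the standard way [SW14]. We write $\varepsilon$ for the advantage against $i\mathcal O$ and the PRF. Their security parameter is chosen last, and can make $\varepsilon$ as small as $2^{-p}$ for any given polynomial $p$. Obfuscated circuits are padded to the largest size that occurs in the proof.

### 3.3 Two lemmas on classical obfuscation

**Lemma 3.4 (Shifting a PRF).** *Let $F$ be a puncturable PRF on $d$-bit inputs. Let a classical circuit $C$ and an efficiently preparable state $\sigma$ use $F$ only as a subroutine. Let $\Delta$ be a polynomial-size circuit that is independent of the key. Replacing $F$ by $F+\Delta$ changes $(\sigma,i\mathcal O(C))$ with advantage $O(2^d\varepsilon)$.*

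*Proof.* Hybrid $j$ adds $\Delta$ on the inputs less than $j$. To pass to hybrid $j+1$, puncture the key at $j$ and hardwire $F(j)$. This preserves $\sigma$ and the function computed by $C$. Replace the hardwired value by a uniform one, whose distribution is unchanged by adding $\Delta(j)$. Then undo these changes. ∎

**Lemma 3.5 (Hidden point).** *Let $C$, $C'$ and $\pi$ be polynomial-size circuits, where $\pi$ has $k$ output bits and $k^c\ge\lambda$. Let $\sigma$ be an efficiently preparable state. Define $C_e(w)$ to be $C'(w)$ if $\pi(w)=e$, and $C(w)$ otherwise. For uniform $e$, the advantage in distinguishing $(\sigma,i\mathcal O(C_e))$ from $(\sigma,i\mathcal O(C))$ is at most $\eta(k):=2^{-k^c/4}+O(\varepsilon)$.*

This is standard when $g$ is injective. Appendix A proves it for any $g$.

## 4 Encoded Schedules

### 4.1 Definition

A *step* on $n$ logical qubits consists of a set of reads on distinct qubits and two circuits of their values: a one-bit *phase* $f$ and an *output* $o$ of fixed length. A *schedule* is a list of $T$ steps.

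A schedule describes the following machine. The logical qubits start in $|+\rangle^{\otimes n}$, and a pointer starts at 0. The user may move the pointer between $t-1$ and $t$, in either direction, which applies $(-1)^{f_t}$. With the pointer at $t$, the user may coherently add $o_t$ to a register of their own.

### 4.2 Construction

Let $k$ be a parameter and $m=k+n$. There are $T+1$ physical registers of $m$ qubits, named $\star,1,\dots,T$. *Frame $t$* is the Hadamard basis on register $t$ and the standard basis on all other registers. A Pauli operator that is diagonal in frame $t$ has a value that is an affine function of the frame-$t$ outcome.

**Key.** Step $t$ has one *slot* for each of its reads and $k$ further slots called *checks*. The logical operator $\ell_j$ of slot $j$ is its read, or the identity if it is a check. A key assigns to each slot $j$ of step $t$ an operator
$$P_j=\pm X^{\alpha_j}_t\prod_{t'\ne t}Z_{t'}^{\beta_{j,t'}},\qquad \alpha_j,\beta_{j,t'}\in\mathbb F_2^m ,$$
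where $t'$ also ranges over $\star$. The key is *valid* if:

- the $\alpha_j$ within each step are linearly independent; and
- $P_j$ and $P_{j'}$ commute exactly when $\ell_j$ and $\ell_{j'}$ do.

For slots $j,j'$ of steps $t<t'$, the second condition prescribes the bit $\alpha_j\cdot\beta_{j',t}+\alpha_{j'}\cdot\beta_{j,t'}$. By the first condition, these equations in the $\beta$'s have full rank. A uniform valid key can therefore be sampled by choosing the $\alpha$'s, a uniform solution, and uniform signs.

**State.** Let $\mathcal A$ be the algebra generated by the $P_j$. No nonempty product of distinct $P_j$ is a scalar. Hence $P_j\mapsto\ell_j$ extends to a $*$-homomorphism $\varphi$ on $\mathcal A$. Let $\rho$ be the unique element of $\mathcal A$ with
$$\mathrm{Tr}(\rho O)=\langle+|\varphi(O)|+\rangle\quad\text{for all }O\in\mathcal A .$$
Taking $O$ to be a spectral projector of $\rho$ shows that $\rho$ is a state. Explicitly,
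$$\rho=2^{-m(T+1)}\sum_J\langle+|\ell_J|+\rangle\,P_J^\dagger, \tag{1}$$
where $J$ ranges over sets of slots and $P_J,\ell_J$ are ordered products. The nonzero terms form a stabilizer group, which can be found by linear algebra. So $\rho$ is efficiently preparable.

**Masks.** One PRF, with domain separation, provides one-bit functions $F_0,\dots,F_T$ and $m$-bit functions $G_1,\dots,G_T$. For a standard basis string $z$, let $z_t$ be its part on register $t$, and let $z_{\setminus E}$ be its part on the registers outside $E$. Put
$$\theta_t=G_t(z_{\setminus\{t-1,t,t+1\}})\cdot z_t,\qquad \mu_t=F_t(z_{\setminus\{t,t+1\}})+\theta_t+\theta_{t+1},\qquad M_t=(-1)^{\mu_t},$$
with $\theta_0=\theta_{T+1}=0$. The function
$$\nu_t:=\mu_{t-1}+\mu_t=F_{t-1}+F_t+\theta_{t-1}+\theta_{t+1}$$
does not depend on register $t$. It can thus be computed from a frame-$t$ outcome.

> **Construction $\mathsf{Enc}$.** Sample a uniform valid key and a PRF key. Output $\big(M_0\rho M_0,\ i\mathcal O(\mathsf{Prog})\big)$, where $\mathsf{Prog}(t,w)$ treats $w$ as a frame-$t$ outcome and does the following.
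>
> 1. Obtain $\hat w$ by adding $G_t(w_{\setminus\{t-1,t,t+1\}})$ to register $t$ of $w$.
> 2. If some check of step $t$ has value 1 on $\hat w$, reject by returning zeros.
> 3. Let $v$ be the values of the read slots of step $t$ on $\hat w$. Return $\big(\nu_t(w)+f_t(v),\ o_t(v)\big)$.

**Lemma 4.1 (Correctness).** *A user holding an encoded schedule can simulate its machine exactly.*

*Proof.* With the pointer at $t$, the physical state will be an unmasked state conjugated by $M_t$. To move between $t-1$ and $t$, the user runs $\mathsf{Prog}(t,\cdot)$ coherently in frame $t$ and applies its first output as a sign. To obtain $o_t$, the user adds the second output to a register.

Both $M_{t-1}$ and $M_t$ equal $(-1)^{\theta_t}$ times a function of the registers other than $t$. The factor $(-1)^{\theta_t}$ shifts the Hadamard outcome of register $t$ by $G_t$, and line 1 undoes this shift. The sign $(-1)^{\nu_t}$ exchanges $M_{t-1}$ and $M_t$.

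Hence, when the checks pass, the unmasked state is acted on by $f_t$ or $o_t$ evaluated on the operators $P_j$. This operation lies in $\mathcal A$, tensored with the user's registers, and $\varphi$ maps it to the machine's operation. The checks are central in $\mathcal A$ and have value 0 in $\rho$, so they always pass. The definition of $\rho$ now gives the claim. ∎

### 4.3 Security

**Theorem 4.2.** *Each of the following changes to a schedule changes its encoding with advantage $O\big(n\,\eta(k)+n2^{-k}+2^{O(Tm)}\varepsilon\big)$.*

- **Rule 0.** *Add a read that a step does not use, or replace $f_t$ and $o_t$ by equivalent circuits.*
- **Rule 1.** *Let $0\le t\le T$, and let $h$ be a function of reads common to steps $t$ and $t+1$. Add $h$ to both phases. For $t=0$ or $t=T$ only one of these steps exists, and only it is involved. For $t=0$ we require that $(-1)^h$ fix $|+\rangle^{\otimes n}$.*
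- **Rule 2.** *Let $h$ be a function of a set $Q$ of reads common to steps $t-1$, $t$ and $t+1$. Suppose that steps $t\pm1$ also have a read $p\notin Q$, with value $v$, and that step $t$ reads the same qubit in the other basis, with value $v'$. Add $hv$ to the phases of steps $t\pm1$, and replace $v'$ by $v'+h$ in $f_t$ and $o_t$.*

The proof uses additional operators. Take a set of logical reads $q$ on distinct qubits. For each, take a set $E_q$ of steps all of whose reads commute with $q$. A *shadow* of $q$ is a signed product $\zeta_q$ of physical $Z$ operators such that:

- $\zeta_q$ is trivial on the registers in $E_q$;
- on register $\star$ it is a single $Z$, at the index of the qubit of $q$; and
- it commutes with $P_j$ exactly when $q$ commutes with $\ell_j$.

We extend the key by uniform shadows, set $\varphi(\zeta_q)=q$, and define $\rho$ from the enlarged algebra. The generators remain independent. Indeed, the $X$-parts exclude the $P_j$ from any relation, and register $\star$ then excludes the shadows.

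**Claim 4.3.** *Adding an unused read, or adding shadows, does not change the joint state of $\rho$ and the function computed by $\mathsf{Prog}$.*

*Proof.* The $\alpha$'s within each step are independent. So every valid key has the same nonzero number of extensions by the new operator, and the old part of a uniform extended key is uniform. The new operator has a uniform sign that $\mathsf{Prog}$ does not use. Averaging (1) over this sign removes exactly the terms that contain the new operator. ∎

Suppose that step $t$ has a slot $j$ with $\ell_j=q$, and that $t\in E_q$. Then $\zeta_q$ is diagonal in frame $t$. To *tie* $q$ at step $t$ is to make $\mathsf{Prog}(t,\cdot)$ also reject when $P_j$ and $\zeta_q$ have different values on $\hat w$.

**Claim 4.4.** *Adding one tie has advantage $O(\eta(k)+2^{-k})$, whichever other ties are present.*

*Proof.* Let $R_1,\dots,R_k$ be the checks of step $t$, and put $R_{k+1}=P_j\zeta_q$. Use $R_{k+1}$ as a generator in place of $P_j$. It commutes with all generators, has $X$-part $\alpha_j$, and satisfies $\varphi(R_{k+1})=I$.

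Condition on all generators other than $R_1,\dots,R_{k+1}$. This tuple is then uniform among the tuples of signed frame-$t$ operators that commute with the other generators and keep the $X$-parts of step $t$ independent. That set is invariant under $\mathrm{GL}_{k+1}(\mathbb F_2)$, acting by taking products.

Choose a uniform $A\in\mathrm{GL}_{k+1}(\mathbb F_2)$ and let $R'=AR$. Then $A$ is independent of $R'$ and the other generators. These operators determine $\mathcal A$ and $\varphi$, and hence $\rho$.

Let $\pi(w)\in\mathbb F_2^{k+1}$ be the values of $R'$ on $\hat w$, and let $e=A(0,\dots,0,1)^{\mathsf T}$. Apart from the other ties, the two programs behave as follows at step $t$.

- The tied program accepts when $\pi(w)=0$, and uses the value of $\zeta_q$ for $q$.
- The untied program does the same. It also accepts when $\pi(w)=e$, and then uses the opposite value for $q$.

The vector $e$ is uniform among nonzero vectors. It is independent of $\pi$, of the state, and of the tied program as just described. Lemma 3.5 applies. ∎

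*Proof of Theorem 4.2.* Rule 0 follows from Claim 4.3 and the security of $i\mathcal O$.

*Rule 1.* Add a shadow of each read of $h$, with $E_q=\{t,t+1\}$, and tie these reads at both steps. Let $\tilde h$ be $h$ evaluated on the shadows. It is a function of $z_{\setminus\{t,t+1\}}$, so Lemma 3.4 lets us replace $F_t$ by $F_t+\tilde h$.

This adds $\tilde h$ to $\nu_t$ and $\nu_{t+1}$. On accepted inputs $\tilde h=h$. The new program is therefore equivalent to the tied program of the new schedule, with the original masks.

If $t=0$, the state $\rho$ is also conjugated by $(-1)^{\tilde h}\in\mathcal A$. The result lies in $\mathcal A$. It has the same expectations as $\rho$, because $\varphi((-1)^{\tilde h})$ fixes $|+\rangle^{\otimes n}$. So it equals $\rho$. Finally, remove the ties and the shadows.

*Rule 2.* Add shadows of the reads $q\in Q$ with $E_q=\{t-1,t,t+1\}$, and tie them at all three steps. Add a shadow $\zeta_p$ with $E_p=\{t-1,t+1\}$, and tie it at those two steps.

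The value of $\zeta_p$ is $b\cdot z_t+\xi$ for some vector $b$ and some affine function $\xi$ of $z_{\setminus\{t-1,t,t+1\}}$. The function $\tilde h$ depends on the same registers as $\xi$. By Lemma 3.4 we may add $\tilde h\,b$ to $G_t$, and add $\tilde h\,\xi$ to both $F_{t-1}$ and $F_t$.

Then $\mu_{t-1}$ and $\mu_t$ each gain $\tilde h\,(b\cdot z_t+\xi)$, and no other mask changes. So $\nu_t$ is unchanged, while $\nu_{t-1}$ and $\nu_{t+1}$ gain a term that equals $hv$ on accepted inputs.

At step $t$, the value of slot $j$ on $\hat w$ changes by $\tilde h\,(\alpha_j\cdot b)$. The bit $\alpha_j\cdot b$ is 1 exactly when $\ell_j$ anticommutes with $p$. Thus $v'$ becomes $v'+h$, and the checks, ties and other reads are unaffected. Conclude as for Rule 1. ∎

## 5 Obfuscation of Block-Encodings

### 5.1 Definition

The logical qubits now consist of an interface $\mathcal I$ of $n_I$ qubits, a work register $\mathcal W$, and one scratch qubit for each of these. A *gate* is a step with zero output.

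A *port* is a pair of steps with zero phase. Each of the two reads all of $\mathcal W$ in the $X$ basis, may read $\mathcal I$, and has zero output unless $x_{\mathcal W}=0$. Fix a left port and a right port.

A *word* is a sequence of gates together with these ports. Its *interior* is the part between the ports. To encode a word, we put the port steps at positions $L,2L,3L,4L$ of a schedule of length $T=5L$. We place the gates in order, and fill the other positions with idle steps.

**Theorem 5.1.** *Let $\kappa=\lceil(8n_I+4\lambda+4)^{1/c}\rceil$. For every polynomial size bound there is an efficient algorithm $\mathsf{BObf}$ that takes a circuit $V$ of phase gates and outputs an encoded word. All gates of this word are in its interior, which has block $\gamma B(V)$ with $|\gamma-\sin(\pi/102)|\le2^{-\kappa}$. The advantage in distinguishing $\mathsf{BObf}(V_0)$ from $\mathsf{BObf}(V_1)$ is at most $2^{-\lambda}$ in each of these cases:*

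1. *$\|B(V_0)-B(V_1)\|\le2^{-\kappa}$.*
2. *$V_1$ is $V_0$ followed by gates on interface qubits that the right port does not read.*

Note that $\kappa$ does not depend on the size of $V$ or on the number of its work qubits.

Two steps are *compatible* if no qubit is read by them in different bases. A step is *off at $v=b$* if $v$ is one of its values and its phase and output vanish whenever $v=b$. We use the following reversible *moves*.

- **(M1)** Add or drop unused reads, or replace circuits by equivalent ones.
- **(M2)** Merge two adjacent compatible gates by adding their phases, or insert a gate with zero phase. Exchange a gate with an adjacent compatible step.
- **(M3)** A *controlled Pauli* is a gate with phase $hv$, where $v$ is the value of a read on qubit $j$ and $h$ depends on other qubits. Exchange it with an adjacent step that is compatible with the reads of $h$. If that step reads $j$ in the other basis, with value $v'$, replace $v'$ by $v'+h$ in it.
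- **(M4)** Delete a gate that ends the word. Delete a gate that begins the word and fixes $|+\rangle^{\otimes n}$.

Rules 0 and 1 let a gate slide through idle steps. If $L$ exceeds the number of gates by a few, each move therefore takes $\mathrm{poly}(T,n)$ applications of Theorem 4.2.

Call two words *connected* if they are joined by $2^{\mathrm{poly}}$ moves through words of polynomial size. Each lemma below uses $2^{O(n)}\cdot\mathrm{poly}$ moves and enlarges a word only temporarily, by a polynomial factor. The lemmas are nested to constant depth. So all of these polynomials can be fixed in advance, in terms of the size bound. Scratch qubits are used only inside Lemma 5.2.

### 5.2 Rewriting lemmas

**Lemma 5.2 (Disjoint supports).** *Let a gate $D$ and an adjacent step $E$ share a read with value $v$. Suppose that one is off at $v=0$ and the other at $v=1$. Then they can be exchanged.*

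*Proof.* Say $D$ is off at $v=0$. For each qubit $i$ that $D$ and $E$ read in different bases, swap $i$ with its scratch qubit $i'$, controlled on $v=1$. Let $\Sigma$ be the resulting sequence of gates. Each has phase $v\,z_ix_{i'}$ or $v\,z_{i'}x_i$.

Such a gate is a controlled Pauli in two ways, with either $i$ or $i'$ as the target. By (M3), it can therefore pass any step that reads $v$ and reads $i$ and $i'$ in a common basis. Unused reads can be added to meet this condition.

Insert $\Sigma\Sigma^{-1}$ before $D$ and move $\Sigma^{-1}$ through $D$. This gives $\Sigma D'\Sigma^{-1}$, where $D'$ reads $i'$ in place of $i$. Now $D'$ is compatible with $E$. The gates of $\Sigma$ pass $E$ without changing it, since their substitutions are trivial at $v=0$ and $E$ is off at $v=1$. Move $E$ across all these gates and restore $D$. ∎

**Lemma 5.3 (Dead gates).** *Let $j\in\mathcal W$, and let $D$ be an interior gate that is off at $x_j=0$. Suppose that no later interior gate reads $Z_j$, or that no earlier one does. Then $D$ can be deleted.*

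*Proof.* Consider the first case. Split every later interior gate into a part that is off at $x_j=0$ and a part that is off at $x_j=1$. The port steps are off at $x_j=1$.

By Lemma 5.2, we can move the parts of the first kind to the end of the word, starting with the rightmost, and delete them by (M4). Then do the same with $D$. Applying this procedure to the word without $D$ gives the same result.

The second case is symmetric, because a gate that is off at $x_j=0$ fixes $|+\rangle^{\otimes n}$. ∎

**Lemma 5.4 (Substitution).** *Let $j\in\mathcal W$, and let $h$ be a function of reads on other qubits. Take a run of consecutive interior gates that contains every interior gate reading $Z_j$. If all gates of the run are compatible with the reads of $h$, then $z_j$ can be replaced by $z_j+h$ throughout the run.*

*Proof.* Insert two copies of the gate with phase $hx_j$ before the run. Move the second through the run by (M3). Delete both by Lemma 5.3. ∎

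**Lemma 5.5 (Counting).** *Let an interior gate have phase $f(y,r)$. Here $r$ lists the $Z$-values of some work qubits that no other interior gate reads, and $y$ lists the remaining values. Let $f'$ be a polynomial-size circuit such that $f(y,\cdot)$ and $f'(y,\cdot)$ have the same mean for every $y$. Then $f$ can be replaced by $f'$.*

*Proof.* Apply Lemma 5.4 with $h$ the indicator of one value of $y$ and of all bits of $r$ but one. This exchanges the values of $f(y,\cdot)$ at two neighbouring points of the cube. Exchanging along a shortest path and back transposes any two points. In the meantime, only points on that path are altered.

Treat the values of $y$ in increasing order, and identify $r$ with an integer. At stage $i$, the current function agrees with $f(y,\cdot)$ on the points $\ge i$. Below $i$ it consists of ones followed by zeros. Reaching stage $i+1$ takes at most one transposition.

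The last stage depends only on the mean of $f(y,\cdot)$. So running the same procedure for $f'$ backwards leads to $f'(y,\cdot)$. Every intermediate phase is described by $f$, $f'$, $y$, $i$, a count of ones, and the values along one path. By (M1) we keep its circuit of polynomial size. ∎

**Remark 5.6 (Branches).** Suppose that every interior gate reads a bit $b$ in the $Z$ basis and is off at $b=0$ or at $b=1$. Call the gates of the first kind *the branch*. By Lemma 5.2, the other gates can be moved together to either end of the interior. Hence Lemmas 5.3–5.5 apply to the branch as if the other gates were absent, for changes that vanish at $b=0$. Before each deletion, we move the other gates to the end away from the port that is used.

### 5.3 Equal blocks

Let $\mathsf W[V]$ be the word whose only gates are the interior $\frac14V$. The scalar $\frac14$ is the gate with phase $r_1r_2+r_3r_4$ on fresh work qubits.

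**Lemma 5.7.** *If $B(V_0)=B(V_1)$, then $\mathsf W[V_0]$ and $\mathsf W[V_1]$ are connected.*

*Proof.* Let both circuits use work qubits $\mathcal W_0$, and let $u$ be a fresh work qubit. Let $\widehat V$ consist of:

- the gates of $V_0$, controlled on $u=0$;
- the gates of $V_1$, controlled on $u=1$;
- a final gate with zero phase that reads all of $\mathcal I$ in the $X$ basis.

Suppose that gate $t$ of $\widehat V$ has $k_t$ reads in the $X$ basis, and put $K=\sum_tk_t$. Take fresh work registers: a qubit $b$, a register $r$ of $K+4$ qubits, and registers $a_t,a'_t$ of $k_t$ qubits each. We use the names of these registers for their $Z$-values, and write $a,a'$ for the concatenations.

Let $\mathsf W(p_0,p_1)$ be a word whose interior is a gate with phase $s(u,b,r,a,a')$ followed by $\widehat V$, where $s(u,\cdot)$ has mean $p_u$. By Lemma 5.5, all polynomial-size choices of $s$ give connected words.

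**Step 1: $\mathsf W[V_0]$ is connected to $\mathsf W(\frac12,0)$.** The function $s=ur_1+(1+u)r_2r_3$ has overall mean $\frac14$. By Lemma 5.5 it can replace the scalar gate of $\mathsf W[V_0]$. Its means for $u=0$ and $u=1$ are $\frac12$ and $0$.

It remains to turn $V_0$ into $\widehat V$. After splitting the gates of $V_0$ according to $u$, this only requires deleting or inserting gates $D$ that are off at $u=0$ and do not read $r$.

To delete such a gate, split the term $ur_1$ off $s$, so that no other interior gate reads $r_1$. Move this term to just before $D$. Split $D$ into parts $D^0$ and $D^1$, active when $x_{r_1}=0$ and $x_{r_1}=1$ respectively. Move the term $ur_1$ past $D^0$ by (M3). This replaces $x_{r_1}$ by $x_{r_1}+u$ in $D^0$. Since $D^0$ is off at $u=0$, it is now off at $x_{r_1}=0$. Lemma 5.3 deletes $D^0$ on the left and $D^1$ on the right. Insertion is the reverse.

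In the same way, $\mathsf W[V_1]$ is connected to $\mathsf W(0,\frac12)$.

**Step 2: transferring weight.** Let $\tau=2^{-K}$, and let $(p_0,p_1)=(\frac12-j\tau,\ j\tau)$ with $0\le j<2^{K-1}$. We connect $\mathsf W(p_0,p_1)$ to $\mathsf W(p_0-\tau,p_1+\tau)$. Together with Step 1, this proves the lemma.

Let $s'(u,r)$ be a threshold function whose means for $u=0$ and $u=1$ are $2p_0-\tau$ and $2p_1+\tau$. For $\sigma\in\{0,1\}$ put
$$s_\sigma=(1+b)\,s'(u,r)+b\,(\sigma+u+a\cdot a').$$
The function $a\cdot a'$ has mean $\tau$. So $s_0$ has means $(p_0,p_1)$, and $s_1$ has means $(p_0-\tau,p_1+\tau)$. We will bring the two words to forms that are connected.

Split every gate according to $b$, and work in the branch $b=1$ as in Remark 5.6. We omit the factor $b$ from all phases and substitutions.

*Expanding the gates.* Let gate $t$ of $\widehat V$ have phase $f_t(z,x)$, where $x$ lists its $X$-values. Merge the term $a_t\cdot a'_t$ into it. For every $(z,x)$, the two functions
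$$f_t(z,x)+a_t\cdot a'_t\qquad\text{and}\qquad f_t(z,a'_t)+a_t\cdot(a'_t+x)$$
have the same mean over $(a_t,a'_t)$, namely $2^{-k_t}(-1)^{f_t(z,x)}$. By Lemma 5.5 we may replace the first by the second.

The new gate splits into a gate with only $Z$-reads and the gate $(-1)^{a_t\cdot x}$. The latter is a product of Pauli $X$ gates controlled by the bits of $a_t$.

*Collecting the paths.* Move all these controlled Paulis to the right by (M3), and merge the remaining gates. The branch becomes one gate with only $Z$-reads, followed by $X^{\Lambda(a)}$ for a linear map $\Lambda$.

Lemma 5.3 deletes the factors of $X^{\Lambda(a)}$ that act on $\mathcal W_0$. Let $y$ be the register $a_t$ of the final gate of $\widehat V$. The part of $\Lambda(a)$ on $\mathcal I$ is $y$ plus a linear function of the other $a_t$. By Lemma 5.4 we may substitute for $y$ so that this part is just $y$.

The branch is now a gate with phase $\sigma+\Phi(z_{\mathcal I},y,\omega)$, followed by $X_{\mathcal I}^{y}$. Here $\omega$ consists of $z_{\mathcal W_0}$, $u$, $a'$ and the other $a_t$. The function $\Phi$ has polynomial size and does not depend on $\sigma$. No other gate of the branch reads $\omega$.

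*Cancellation.* Averaged over $(a_t,a'_t)$, the expanded gate $t$ is $2^{-k_t}$ times the original gate. So for $\sigma=0$ the block of the expanded branch is
$$\tau\cdot\tfrac12\big(B(V_0)-B(V_1)\big)=0 .$$
Collecting the paths preserved this block. The exchanges preserve the operator, the deleted factors fix $\langle+|_{\mathcal W_0}$, and the substitution only permutes the terms of an average.

In the final form, the entry of the block in row $z+y$ and column $z$ is $2^{-n_I}\,\mathbb E_\omega(-1)^{\Phi(z,y,\omega)}$. Hence $\Phi(z,y,\cdot)$ has mean zero for all $z$ and $y$. So does $1+\Phi(z,y,\cdot)$. Lemma 5.5 now connects the word for $\sigma=0$ to the word for $\sigma=1$. ∎

### 5.4 Close blocks

*Proof of Theorem 5.1.* We have $\sin(\pi/102)<1/32$. Choose a dyadic $\gamma\le1/32$ of $O(\kappa)$ bits with the required accuracy, and define
$$\mathsf{BObf}(V)=\mathsf{Enc}\big(\mathsf W[\tfrac18(32\gamma V)]\big).$$
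Case 2 follows from (M2) and (M4): move the extra gates through the right port and delete them.

For case 1, put $B_i=B(32\gamma V_i)$. The entries of $B_0$ and $B_1$ differ by at most $2^{-\kappa}$. They are integer multiples of $2^{-d}$ for a polynomial $d$, since phase gates have dyadic entries.

Order the entries row by row. Let $B^{(j)}$ take its first $j$ entries from $B_1$ and the rest from $B_0$. If entry $j+1$ is in row $y$ and column $x$, then
$$B^{(j)}=\Pi_{<y}B_1+\Pi_yB_1\Pi_{<x}+\Pi_yB_0\Pi_{\ge x}+\Pi_{>y}B_0 ,$$
where the $\Pi$'s project onto ranges of standard basis states.

For a Boolean function $s$ with mean $\bar s$, the constructions of Section 3.1 give a polynomial-size circuit $V^{(j)}[s]$ with block
$$\tfrac18\big(B^{(j)}+\bar s\,|y\rangle\langle x|\big).$$
It averages the four terms above, the term $\bar s\,X^{x+y}\Pi_x$, and three zero terms. The function $s$ appears in just one gate.

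Let $s$ take inputs $(r_0,i,e')$ of $1$, $d$ and $\kappa$ bits. The function $s_*=r_0$ has mean zero. Let $\Delta$ be entry $j+1$ of $B_1-B_0$. For $e\in\{0,1\}^\kappa$, obtain $s_e$ from $s_*$ by flipping its value on the inputs with
$$e'=e,\qquad i<|\Delta|2^{d+\kappa},\qquad r_0=[\Delta>0].$$
The bound on $i$ is an integer that is at most $2^d$, so $s_e$ has mean exactly $\Delta$. Two facts follow.

- The encodings of $\mathsf W[V^{(j)}[s_*]]$ and $\mathsf W[V^{(j)}[s_e]]$ have the same keys and state. Their programs differ only where the decoded value of $e'$ equals $e$. For uniform $e$, Lemma 3.5 bounds the advantage by $\eta(\kappa)$.
- For every $e$, the block of $V^{(j)}[s_e]$ is $B^{(j+1)}/8$. By Lemma 5.7, its word is connected to that of the next hybrid.

Lemma 5.7 also connects the first and last hybrids to the two real words.

**Parameters.** The total number $N$ of applications of Theorem 4.2 is $2^{\mathrm{poly}}$. The numbers $N$, $n$ and $T$ are determined by $\lambda$ and the size bound, and do not depend on $k$. The total advantage is at most
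$$4^{n_I}\eta(\kappa)+N\cdot O\big(n\,\eta(k)+n2^{-k}+2^{O(Tm)}\varepsilon\big).$$
By the choice of $\kappa$, we have $4^{n_I}2^{-\kappa^c/4}\le2^{-\lambda-1}$. Choose a polynomial $k$, and then the security parameter that governs $\varepsilon$, so that the remaining terms total at most $2^{-\lambda-1}$. The counts and entries hardwired in the hybrids are non-uniform advice of polynomial length. ∎

## 6 Quantum Obfuscation

### 6.1 Construction

Choose an input register $\mathcal X\subseteq\mathcal I$ and an output register $\mathcal Y\subseteq\mathcal I$. We use the following ports.

- The left port is *open* when the $X$-values of $\mathcal W$ and of $\mathcal I\setminus\mathcal X$ are all zero. Its two steps then output $(1,z_{\mathcal X})$ and $(1,x_{\mathcal X})$.
- The right port is *open* when $x_{\mathcal W}=0$. Its two steps then output $(1,z_{\mathcal Y})$ and $(1,x_{\mathcal Y})$. It does not read $\mathcal I\setminus\mathcal Y$.

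A closed port outputs zeros.

By Lemma 4.1, the evaluator can apply the interior and its inverse, and can reflect about the subspace on which either port is open. At an open port it can also swap $\mathcal X$ or $\mathcal Y$ with a register of its own. Indeed, the $Z$-values give CNOT gates in one direction and the $X$-values give CNOT gates in the other.

Suppose that $B(V)$, restricted to the states that open the left port, is within $\delta$ of an isometry $M$. By Imported Theorem 3.1(1) with $d=51$, the evaluator can apply $M$ and arrive at an open right port, with error $O(\delta+2^{-\kappa})$. Reversing this procedure applies $M^\dagger$ on the range of $M$. We call these procedures *going right* and *going left*.

*Proof of Theorem 1.1.* Let $Q$ have input and output register $\mathcal X_1$. Let $C$ be its unitary circuit before any qubit is discarded, and let $\mathcal X_2$ be a second register of the same size. As in [HT25], we conjugate by $C$ to cancel its global phase and its garbage. The circuit $C^\dagger\,\mathrm{SWAP}_{\mathcal X_1\mathcal X_2}\,C$ has block
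$$(Q^\dagger\otimes\mathrm{id})(\mathrm{SWAP}),$$
where $Q^\dagger$ is the adjoint of the channel $Q$. Let $V_Q$ be the real form of this circuit. Its interface $\mathcal I=\mathcal X=\mathcal Y$ consists of $\mathcal X_1$, $\mathcal X_2$ and the extra qubit. The obfuscation is $\mathsf{BObf}(V_Q)$.

*Security.* We have $\|B(V_{Q_0})-B(V_{Q_1})\|\le\|Q_0-Q_1\|_\diamond$, so Theorem 5.1 applies.

*Correctness.* Suppose that $Q$ is within $\delta$ of the channel of a unitary $U$. Then $B(V_Q)$ is within $\delta$ of the real form of the unitary $\psi\otimes\chi\mapsto U^\dagger\chi\otimes U\psi$.

To evaluate on $\psi$, swap $\psi\otimes|0\rangle\otimes|{-i}\rangle$ into $\mathcal I$ and go right. Swap out the result, putting $|+\rangle$ qubits in its place, and keep $U\psi$. Then go left. Up to error $O(\delta+2^{-\kappa})$, the left port is open again and the logical state is independent of $\psi$. Errors add over successive evaluations.

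*Pseudo-deterministic circuits.* Let $Q$ compute the function $f$. The value of $\kappa$ for the map $|x,y\rangle\mapsto|x,y+f(x)\rangle$ depends only on $\lambda$ and the lengths of $x$ and $y$.

Reduce the error of $Q$ to $2^{-2\kappa-6}$ by taking a majority. Run the result on a copy of $x$, add its output to $y$, and uncompute. This circuit preserves $x$, so its error on superpositions is at most its worst error over $x$. It is therefore within diamond distance $2^{-\kappa-1}$ of the unitary above. Two circuits for the same $f$ thus give equivalent circuits, which we obfuscate as before. ∎

### 6.2 Application: Arbitrary circuits

*Proof of Theorem 1.2.* Let $Q_0$ and $Q_1$ have width $w$ and $n_Y$ output qubits. Take the real form of the dilation of $Q_i$, treating the extra qubit as an input that is later discarded. This gives a real isometry $V_i:\mathcal X\to\mathcal Y\otimes\mathcal E$.

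The channel of $V_i$ applies $Q_i$ or its complex conjugate, according to a measurement of the extra qubit. It is therefore determined by the channel $Q_i$, and the evaluator obtains $Q_i$ by supplying $|{-i}\rangle$.

Pad $\mathcal E$ so that there is an embedding $\iota:\mathcal X\otimes\mathcal Y\to\mathcal E$ that appends $|+\rangle$ qubits. Define the isometry
$$D|x\rangle=2^{-n_Y/2}\sum_y|y\rangle\otimes\iota|x,y\rangle .$$
Put $\delta=2^{-\lambda}$, $\tau=\delta\,4^{-n_Y-1}$ and $J=(1-\delta)/\tau$. With a two-qubit flag, define for $0\le j\le J$ the isometries
$$T_j=\sqrt{1-\delta-j\tau}\;|0\rangle\otimes V_0+\sqrt{j\tau}\;|1\rangle\otimes V_1+\sqrt\delta\;|2\rangle\otimes D .$$

We use Theorem 5.1 with security parameter $\lambda'=2\lambda+2w+4$. The interface has $O(w)$ qubits. It holds $\mathcal Y$, $\mathcal E$, the flag, and the ancillas of the circuits below. Let $\kappa'$ be the resulting closeness parameter. All approximations below are made to error a small constant times $2^{-\kappa'}$. This affects the sizes of the circuits but not their widths.

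Let $U_j$ be a circuit of phase gates whose block first projects $\mathcal I\setminus\mathcal X$ onto $|+\rangle$, and then approximately applies $T_j$, leaving the remaining ancillas in $|+\rangle$. The isometry $T_0$ involves only $Q_0$, and we build $U_0$ from $Q_0$ alone. The obfuscation of $Q_0$ is $\mathsf{BObf}(U_0)$.

*Correctness.* The evaluator swaps in its input, goes right, and swaps out $\mathcal Y$. The error is $O(\delta+2^{-\kappa'})$.

*Security.* Define $N_i$ on $\mathcal E$ by
$$N_i\,\iota|x,y\rangle=2^{-n_Y/2-1}\langle y|V_i|x\rangle ,$$
and let it vanish on the orthogonal complement of the range of $\iota$. It has three properties.

1. $(I\otimes N_i)\sqrt\delta\,D=\sqrt\tau\,V_i$, directly from the definitions.
2. $2N_i$ is the block of a circuit with $O(w)$ ancillas. The circuit applies $V_i$ to $x$, and projects its output in $\mathcal Y$, together with $y$, onto the maximally entangled state. In particular $\|N_i\|\le\frac12$.
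3. On the range of $\iota$, the matrix $N_i^{\mathsf T}N_i$ is $2^{-n_Y-2}$ times the Choi matrix of the channel of $V_i$.

Put $S_i=\sqrt{I-N_i^{\mathsf T}N_i}$. Properties 2 and 3 give $\|S_0-S_1\|=O(2^w\|Q_0-Q_1\|_\diamond)$. We set $\kappa=\kappa'+w+O(1)$, so that for equivalent circuits this is within our error budget.

On flag values 2 and 3, define the orthogonal matrix
$$O_i=\begin{pmatrix}S_i&-N_i^{\mathsf T}\\ N_i&\sqrt{I-N_iN_i^{\mathsf T}}\end{pmatrix},$$
and let it act trivially on the other flag values. This matrix is efficient. We have $O_i=\sqrt{I-H^2}-ZH$, where
$$H=\begin{pmatrix}0&N_i^{\mathsf T}\\ N_i&0\end{pmatrix},\qquad Z=\mathrm{diag}(I,-I).$$
The Taylor polynomial of $\frac12\sqrt{1-x^2}$ of degree $O(\kappa')$ is even and bounded by 1 on $[-1,1]$. It is accurate enough on $[-\frac12,\frac12]$. Imported Theorem 3.1(2) and an average with $-ZH/2$ therefore give a block close to $O_i/4$. Scale it to $\sin(\pi/14)\,O_i$ and apply Imported Theorem 3.1(1) with $d=7$. After Solovay–Kitaev and taking the real form, we have a polynomial-size circuit of phase gates that approximates $O_i$ using $O(w)$ ancillas.

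Now apply four operations to the flag and $\mathcal E$ in $T_j$, for $j<J$.

1. Apply $O_1$. By property 1, the term with flag 2 becomes $\sqrt\delta\,|2\rangle\otimes S_1D+\sqrt\tau\,|3\rangle\otimes V_1$.
2. Rotate the flag in the span of $|1\rangle$ and $|3\rangle$, to merge the two $V_1$ terms into $\sqrt{(j+1)\tau}\,|1\rangle\otimes V_1$.
3. Rotate the flag in the span of $|0\rangle$ and $|3\rangle$, to split $\sqrt\tau\,|3\rangle\otimes V_0$ off the $V_0$ term.
4. Apply $O_0^{-1}$. Up to error $\|S_0-S_1\|$, this turns $\sqrt\delta\,|2\rangle\otimes S_1D+\sqrt\tau\,|3\rangle\otimes V_0$ into $\sqrt\delta\,|2\rangle\otimes D$.

The result is $T_{j+1}$, up to the allowed error.

These operations act only on interface qubits outside $\mathcal Y$. By case 2 of Theorem 5.1, we may append them to $U_j$. By case 1, we may then replace the whole circuit by $U_{j+1}$.

After $J$ rounds, exchange flag values 0 and 1 in the same way. This gives the obfuscation of $Q_1$. The total advantage is at most $2(J+1)2^{-\lambda'}\le2^{-\lambda}$. ∎

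## Appendix A: Remaining Proof from Section 3.3

*Proof of Lemma 3.5.* Following [BPW16], we use a hash to isolate one preimage of $g$.

Choose $i$ such that the set
$$S=\{s\in\{0,1\}^k:\ 2^i\le|g^{-1}(g(s))|<2^{i+1}\}$$
has density at least $1/(k+1)$. Let $d=\lfloor k^c/3\rfloor$. Sample $s$ from $S$, and sample a random linear map $h$ with $i+d+1$ output bits. Except with probability $2^{-d}$, the pair $(g(s),h(s))$ determines $s$.

Suppose that a distinguisher has advantage $\alpha$. We use it to predict $r\cdot s$ from $(g(s),h,h(s),r)$. Choose a uniform shift $e'$ and a uniform bit $b$. Obfuscate the circuit that sets $s'=\pi(w)+e'$, outputs $C'(w)$ if
$$g(s')=g(s),\qquad h(s')=h(s),\qquad r\cdot s'=b,$$
and outputs $C(w)$ otherwise.

Assume that $s$ is determined. If $b=r\cdot s$, this circuit is equivalent to $C_e$ for the uniform point $e=s+e'$. Otherwise it is equivalent to $C$. Run the distinguisher, and output $b$ if it answers "$C_e$" and $1+b$ if not. The prediction is correct with probability at least $\frac12+\alpha'/2$, where $\alpha'=\alpha-O(2^{-d}+\varepsilon)$.

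If $\alpha'\le0$ we are done. Otherwise, Imported Theorem 3.2 recovers $s$ from $(g(s),h,h(s))$ with probability at least $\alpha'^2$.

To invert $g$, sample $h$, guess the hash value uniformly, and run this extractor. Each image of $S$ has at least $2^i$ preimages. Each preimage's hash is guessed with probability $2^{-i-d-1}$, and the events of outputting different preimages are disjoint. The inverter therefore succeeds with probability at least $\alpha'^2\,2^{-d-1}/(k+1)$.

This probability is at most $2^{-k^c}$. Hence $\alpha\le O(\sqrt k)\,2^{-k^c/3}+O(\varepsilon)\le\eta(k)$ for large $k$. ∎
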